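# A real-variable characterization of operator Lipschitz functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize operator Lipschitz functions on the line and the circle, and commutator Lipschitz functions on any closed plane set. The condition is a packing estimate for the annuli on which the function is badly approximated by functions $\alpha z+\gamma-\beta/(z-a)$. It follows from a two-sided estimate for the trace norm of the divided difference on $L^2(\mu)$, valid for arbitrary $\mu$ with absolute constants. We deduce an inverse function theorem for operator Lipschitz functions and a trace class criterion for truncated Toeplitz operators on every model space. We also show that the Aleksandrov–Peller bound for operator moduli of continuity is sharp.

## 1. Introduction

A function $f$ on $\mathbb R$ is *operator Lipschitz* if $\|f(H_1)-f(H_2)\|\le C\|H_1-H_2\|$ for all self-adjoint $H_1,H_2$. Equivalently, $\|[f(H),R]\|\le C\|[H,R]\|$ for all self-adjoint $H$ and bounded $R$. The estimates of Potapov and Sukochev for Fredholm modules [PS1] start from a sufficient condition for this property. The problem of describing the whole class goes back to M. G. Krein.

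### What was known

In the Schatten norms $S_p$, $1<p<\infty$, every Lipschitz function satisfies the estimate [PS2], and there is a weak type bound at $p=1$ [CPSZ]. In the operator and trace norms, Lipschitz continuity is not enough, as Farforovskaya showed. Peller [P2] proved that $f\in B^1_{\infty,1}$ is sufficient and that $f\in B^1_{1,1}$ locally is necessary. There is a stronger necessary condition of Carleson measure type, and there are weaker sufficient conditions due to Arazy, Barton and Friedman [ABF] and to Aleksandrov. See the survey [AP3].

The known exact descriptions are operator-theoretic. The function $f$ is operator Lipschitz if and only if the divided difference
$$\mathfrak Df(x,y)=\frac{f(x)-f(y)}{x-y},\qquad \mathfrak Df(x,x):=0,$$
is a Schur multiplier. This holds if and only if the Lifshitz–Krein trace formula is valid for $f$ [P3]. To my knowledge, no necessary and sufficient condition in terms of the local regularity of $f$ was known.

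### Results

An *annulus* is a set $A=\{z\in\mathbb C:r<|z-c|<R\}$ with $0\le 2r\le R$ and $0<R<\infty$. Punctured discs are included. A *packing* is a finite family of pairwise disjoint annuli.

Let $\mu$ be a finite positive Borel measure with compact support $X\subset\mathbb C$. A *Loewner kernel* is a Borel function $K$ with $(x-y)K(x,y)=f(x)-f(y)$ for some $f$. Its diagonal values are arbitrary, and null sets are ignored. For an annulus $A$ put
$$\omega(A)=\inf_{\alpha,\beta\in\mathbb C,\ a\notin A}\left(\iint_{A\times A}\Big|K(x,y)-\alpha-\frac{\beta}{(x-a)(y-a)}\Big|^2d\mu(x)\,d\mu(y)\right)^{1/2}.$$
The subtracted kernel is the divided difference of $\alpha z-\beta/(z-a)$. Let $N(t)$ be the supremum of the number of disjoint annuli with $\omega(A)>t$, and put
$$W(K,\mu)=\int_0^\infty N(t)\,dt .$$

For $f$ continuous on a closed set $E\subset\mathbb C$, let $\|f\|_{\mathrm{CL}(E)}$ be the best constant in $\|[f(H),R]\|\le C\|[H,R]\|$, where $H$ is normal with spectrum in $E$. For subsets of the line or the circle this is the operator Lipschitz seminorm [AP3].

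**Theorem A.** *With absolute constants,*
$$\|f\|_{\mathrm{CL}(E)}\asymp\|f\|_{\mathrm{Lip}(E)}+\sup_\mu W(\mathfrak Df,\mu),$$
*where $\mu$ ranges over the finitely supported probability measures on $E$. In particular, a function on $\mathbb R$ or $\mathbb T$ is operator Lipschitz if and only if the right side is finite.*

The criterion retains a supremum over measures, but it involves no operators or Hilbert space factorizations. It comes from a theorem for each fixed measure. Write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms of integral operators on $L^2(\mu)$.

**Theorem B.** *For every $\mu$ and every Loewner kernel $K\in L^2(\mu\times\mu)$, with absolute constants,*
$$\|K\|_1\asymp\|K\|_2+W(K,\mu).$$

For Lebesgue measure on the circle, the trace class problem is solved by Peller's theorem on Hankel operators [P1]. Theorem B assumes no doubling or growth condition.

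The pole in the definition of $\omega$ cannot be omitted. Take $K=1/(xy)$ and $\mu=\sum_{j=1}^n4^{-j}\delta_{2^{-j}}$, so that $\|K\|_1=n$. On $l\ge4$ consecutive atoms the distance from $K$ to the constants is $\asymp l$. With constants alone we would therefore get $W\gtrsim n\log n$.

**Theorem C.** *If $\Phi\in C^\infty(\mathbb R^2)$, $\Phi(0)=0$, and $K$ is a Loewner kernel with $|K|\le1$, then $\|\Phi\circ K\|_1\le C_\Phi\|K\|_1$ for every $\mu$. Consequently, if $c>0$ and $c|x-y|\le|f(x)-f(y)|\le|x-y|$ on $E$, then*
$$\|f^{-1}\|_{\mathrm{CL}(f(E))}\le C_c\|f\|_{\mathrm{CL}(E)}.$$
*Thus a real operator Lipschitz function that is bi-Lipschitz satisfies $\|f(H_1)-f(H_2)\|\asymp\|H_1-H_2\|$.*

Finally, let $\Omega_f(\delta)$ be the supremum of $\|f(H_1)-f(H_2)\|$ over self-adjoint pairs with $\|H_1-H_2\|\le\delta$. Aleksandrov and Peller [AP1] proved that $\Omega_f(\delta)\lesssim\delta\int_\delta^\infty\psi(t)t^{-2}dt$ if $f$ has modulus of continuity $\psi$. In [AP2] they left open whether this is sharp. For bounded Lipschitz functions their lower bound is $\delta\sqrt{\log(2/\delta)}$.

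**Theorem D.** *For every modulus of continuity $\psi$ there is $f:\mathbb R\to\mathbb R$ with $|f(x)-f(y)|\le\psi(|x-y|)$ and*
$$\Omega_f(\delta)\gtrsim\delta\int_\delta^\infty\frac{\psi(t)}{t^2}\,dt\qquad\text{for all }\delta>0.$$
*In particular, the sharp order for bounded Lipschitz functions is $\delta\log(2/\delta)$.*

Sections 2–6 prove Theorem B. Section 7 deduces Theorems A and C and treats truncated Toeplitz operators. Section 8 proves Theorem D, independently of the rest, by computing with a singular measure.

Three ideas are borrowed. Adaptive piecewise approximation follows Birman and Solomyak [BS]. Lemma 2 is in the spirit of Callahan and Kosaraju [CK]. Lemma 4 is the displacement rank argument, as in [BT].

### Notation

Implicit constants are absolute unless stated otherwise. We write $\|T\|_D$ for the norm in $L^2(D\times D,\mu\times\mu)$, and $\sigma_d(T)$ for the Hilbert–Schmidt distance from $T$ to the operators of rank at most $d$. Put
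$$(u\otimes v)(x,y)=u(x)v(y),\qquad k_s(x)=\frac1{x-s},\qquad k_\infty=1.$$
Each $\beta k_s\otimes k_s$ is a Loewner kernel.

For disjoint sets $D_i$ we have $\sum\|T\|_{D_i}\le\|T\|_1$ and $\sum\|T\|^2_{D_i}\le\|T\|_2^2$. Splitting off the best rank $d$ approximation gives
$$\#\{i:\|T\|_{D_i}>t\}\lesssim \sqrt d\,\|T\|_2/t+\sigma_d(T)^2/t^2.\tag{1}$$

## 2. Geometry of annuli

For $A=\{r<|z-c|<R\}$ put $\lambda A=\{r/\lambda<|z-c|<\lambda R\}$. Since $R\ge2r$, annuli have the following property.

(P) If $x\in\overline A$ and $0<s\le\operatorname{diam}A$, then $A\cap B(x,s)$ contains a disc of radius $s/8$.

For a Möbius map $\varphi$, let $d_\varphi(D)$ be the diameter of $\varphi(D)$ in the chordal metric $|y-z|/(\langle y\rangle\langle z\rangle)$, where $\langle z\rangle=(1+|z|^2)^{1/2}$.

**Lemma 1.** *Let $\mathcal D$ be a packing.*

(a) *$\sum_{D\in\mathcal D}d_\varphi(D)^2\lesssim1$ for every Möbius map $\varphi$.*

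(b) *For any annulus $A$, only $O(1)$ members of $\mathcal D$ meet $A$ without lying in $2A$.*

(c) *Given $q\ge1$ Möbius maps and $0<\delta<1$, we can discard $O(q/\delta^2)$ members and divide the rest into $O(q^2/\delta^2)$ groups, so that the union $P$ of each group has $d_\varphi(P)\le\delta$ for each given $\varphi$.*

*Proof.* (a) A Möbius map is an affine map followed by a rotation of the sphere, so we may take $\varphi(z)=z$. Let $x\in\overline D$ minimize $|x|$, and put $s=\min(\operatorname{diam}D,\langle x\rangle)$. Then $d_\varphi(D)\le2s/\langle x\rangle^2$. By (P), the spherical area of $D$ is $\gtrsim s^2/\langle x\rangle^4$. Sum the areas.

(b) Such a member contains the centre $c$, or has $d_\varphi(D)\gtrsim1$ for $\varphi=(z-c)/R$ or, if $r>0$, for $\varphi=(z-c)/r$.

(c) Discard the members with $d_\varphi(D)>\delta/3$ for some given $\varphi$. Choose $O(1/\delta)$ circles on the sphere such that two points in the same position relative to every circle are within $\delta/3$ of each other. Pull these circles back by all the maps. The resulting $O(q/\delta)$ circles determine $O(q^2/\delta^2)$ position patterns. Group the annuli by the pattern of one chosen point. ∎

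A *cover of size $n$* is a family $\mathcal T$ of at most $n$ annuli, each meeting $X$, with the following properties:

- at most $n$ points of $X$ lie outside its union;
- each point of $X$ has a punctured neighbourhood that misses $X$ or lies in a member of $\mathcal T$;
- the annuli $4A$, $A\in\mathcal T$, can be divided into $O(1)$ packings.

Lemma 1(b) gives the following for such a cover.

(L) In any packing, all but $O(n)$ of the members that meet $X$ lie in $2A$ for some $A\in\mathcal T$.

Let $Z$ be a finite set. A nonempty $\Gamma\subset Z$ is a *cluster* if $g(\Gamma):=\operatorname{dist}(\Gamma,Z\setminus\Gamma)\ge1000\operatorname{diam}\Gamma$. Singletons and $Z$ itself are clusters. Any two clusters are nested or disjoint, so there are at most $2|Z|$ of them.

**Lemma 2.** *For finite nonempty $Z\subset\mathbb C$ there is a cover of size $O(|Z|)$ whose members satisfy $4A\cap Z=\emptyset$. For each member $A$ there is a set $\Gamma$, either empty or a cluster, such that every $D\subset2A$ satisfies*
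$$\operatorname{dist}(s,D)\ge3\operatorname{diam}\Gamma\quad(s\in\Gamma),\qquad \operatorname{dist}(s,D)\ge\operatorname{diam}D\quad(s\in Z\setminus\Gamma).\tag2$$

*Proof.* Redefine $g(Z)$ to be a sufficiently large finite number. For each cluster fix $z_\Gamma\in\Gamma$ and put
$$U_\Gamma=\{8\operatorname{diam}\Gamma<|z-z_\Gamma|<g(\Gamma)/16\}.$$
The annuli $4U_\Gamma$ miss $Z$, and (2) holds. They are also pairwise disjoint. Indeed, if $\Gamma\subsetneq\Gamma'$, then $g(\Gamma)\le\operatorname{diam}\Gamma'$, so $4U_\Gamma$ lies in the hole of $4U_{\Gamma'}$. If $\Gamma\cap\Gamma'=\emptyset$, then $|z_\Gamma-z_{\Gamma'}|\ge\max(g(\Gamma),g(\Gamma'))$.

For $x\in X\setminus Z$, let $z\in Z$ be a nearest point and put $\delta=\delta(x)=|x-z|$. Call $x$ *thick* if some $z'\in Z$ satisfies $\delta/100\le|z-z'|\le100\delta$. If $x$ is not thick, then $\Gamma=Z\cap B(z,\delta/100)$ is a cluster and $x\in U_\Gamma$.

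To treat the thick points, enumerate $Z$ so that $z_{i+1}$ is a point farthest from $\{z_1,\dots,z_i\}$. Call that distance $\rho_i$, with $\rho_{|Z|}=0$. For thick $x$, let $l$ be the first index with $\rho_l<\delta/300$. Among $z_1,\dots,z_l$ there are two distinct points within $\delta/300$ of $z$ and $z'$ respectively. If the later one is $z_{i+1}$, then
$$\delta/300\le\rho_i\le101\delta,\qquad |x-z_{i+1}|\le102\delta .$$
Hence a set of thick points satisfying $|c-c'|\ge\min(\delta(c),\delta(c'))/20$ for $c\ne c'$ has $O(1)$ elements for each $i$. Choose a maximal such set, and add the punctured discs $A=\{0<|z-c|<\delta(c)/20\}$ to our family. They cover all thick points except possibly their centres. They satisfy (2) with $\Gamma=\emptyset$, and their enlargements $4A$ miss $Z$ and have bounded overlap.

Drop the annuli that miss $X$. Each uncovered point of $X$ is the centre of one of the punctured discs constructed, which gives the second property of a cover. By (P) and bounded overlap, each $4A$ meets only $O(1)$ others of equal or larger diameter. Greedy colouring in order of decreasing diameter gives the third property. ∎

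**Lemma 3.** *Let $\mathcal B$ be a family of annuli meeting $X$, of which at most $n\ge1$ are pairwise disjoint. Suppose each point of $X$ has a punctured neighbourhood containing no member of $\mathcal B$. Then there is a cover of size $O(n)$ whose members satisfy $4A\notin\mathcal B$.*

*Proof.* By Lemma 2, it suffices to find a set of $O(n)$ points meeting every member of $\mathcal B$.

By compactness there are a finite set $F$ and $\rho>0$ such that each member of diameter less than $\rho$ meets $F$. Decrease $\rho$ so that such members through different points of $F$ are disjoint. Then at most $n$ points of $F$ are needed.

Among the other members, choose $D$ with diameter at most twice the infimum, delete all members meeting $D$, and repeat. This stops after at most $n$ steps. By (P), a grid of $O(1)$ points near $D$ meets every member deleted at that step. ∎

## 3. Towers and the upper bound

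Call $P\times Q$ *separated* if, for some $c$ and $\rho\ge0$, one factor lies in $\{|z-c|\le\rho\}$ and the other in $\{|z-c|\ge2\rho\}\setminus\{c\}$. If $P\subset2A$ and $Q\cap4A=\emptyset$, then $P\times Q$ is a disjoint union of two separated rectangles.

**Lemma 4.** *If $T$ is the restriction of a Loewner kernel to a separated rectangle, then $\sigma_{2l}(T)\le2^{-l}\|T\|_2$. Hence $\|T\|_1\lesssim\|T\|_2$.*

*Proof.* Say $\zeta=(x-c)/(y-c)$ has modulus at most $1/2$ on the rectangle. The kernel
$$T\,(1-\zeta^l)=\frac{f(y)-f(x)}{y-c}\sum_{i<l}\zeta^i$$
has rank at most $2l$. ∎

Assume $K\neq0$. Fix an integer $B\ge2$ and put $n_j=B^j$. A *tower* with errors $t_j>0$ consists of covers $\mathcal T_j$ of size $n_j$, and a Loewner kernel $G_A$ on $4A$ for each member $A$, such that:

- $\mathcal T_0=\{A_0\}$, where $X\subset A_0$, $G_{A_0}=0$ and $t_0=\|K\|_2$;
- $\|K-G_A\|_{4A}\le t_j$ for $A\in\mathcal T_j$;
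- each $A\in\mathcal T_{j+1}$ has a *parent* $\hat A\in\mathcal T_j$ with $4A\subset2\hat A$, and $G_A-G_{\hat A}$ has rank at most $4$ on $4A\times4A$.

The next lemma adds a level to a tower.

**Lemma 5.** *Suppose levels $0,\dots,j$ are given, and let $t>0$. For each $A\in\mathcal T_j$ and each annulus $D\subset2A$, prescribe a class of admissible kernels on $D$ that contains $0$ or $G_A$. Call $D$ good if, for some such $A$, an admissible $G$ satisfies $\|K-G\|_D\le t$. Suppose that in each packing at most $M\ge1$ members meet $X$ and are not good. Then there is a cover of size $O(M)$ for which every $4A'$ is good.*

*Proof.* Apply Lemma 3 to the annuli that meet $X$ and are not good. Its last hypothesis follows from the second property of $\mathcal T_j$, because the norm of an $L^2$ kernel on shrinking punctured discs tends to $0$. ∎

Suppose each $x$ in a Borel set $Y\subset X$ is measurably assigned a member $A(x)$ of the tower with $x\in2A(x)$. Let $Y_A$ be the set of $x$ for which $A(x)$ is $A$ or a descendant of $A$. Then $Y_A\subset2A$, and the sets $Y_A$ of one level are disjoint. On $Y\times X$,
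$$K=(K-G_{A(x)})1_{4A(x)}(y)+F,\tag3$$
where
$$F=\sum_{A\ne A_0}\Big[(G_A-G_{\hat A})1_{Y_A\times4A}+(K-G_{\hat A})1_{Y_A\times(4\hat A\setminus4A)}\Big].$$
Indeed, for $x\in Y_A$ the bracket equals $(K-G_{\hat A})1_{4\hat A}(y)-(K-G_A)1_{4A}(y)$, so the sum telescopes.

**Lemma 6.** (a) *For any tower, $\|K\|_1\lesssim B\sum_jn_jt_j$.*

(b) *If all $A(x)$ belong to $\mathcal T_j$, then for every integer $m\ge1$,*
$$\sigma_{32mn_j}(F)\le\sum_{i<j}2^{-m(j-i)}n_i^{1/2}t_i.$$

*Proof.* (a) Assume the sum is finite and fix $j$. For $x\in X$, choose $A(x)\ni x$ at the largest possible level $i(x)\le j$. By Lemma 4, a bracket at level $i+1$ has trace norm $\lesssim t_i+t_{i+1}$.

Now consider the first term of (3). For $i<j$, at most $n_{i+1}$ points have $i(x)=i$, and each contributes a rank one operator of norm at most $t_i$. The rows with $i(x)=j$ have total Hilbert–Schmidt norm at most $n_j^{1/2}t_j$, which tends to $0$. Let $j\to\infty$ and use lower semicontinuity of the trace norm.

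(b) The second terms of the brackets at level $i+1$ have disjoint supports and total Hilbert–Schmidt norm at most $n_i^{1/2}t_i$. By Lemma 4, the whole level is within $2^{-l}n_i^{1/2}t_i$ of an operator of rank $(4+4l)n_{i+1}$. Take $l=m(j-i)$. The ranks add up to at most $8mn_j\sum_{h\ge1}h2^{1-h}=32mn_j$. ∎

**Upper bound in Theorem B.** Suppose $W<\infty$. The numbers $w_n=\inf\{t:N(t)<n\}$ are nonincreasing and have sum $W$. Put $t_{j+1}=2w_{n_j}+B^{-2j-2}t_0$, and admit on $D$ all kernels $\alpha+\beta k_a\otimes k_a$ with $a\notin D$. By (L), Lemma 5 applies with $M=O(n_j)$.

So for every sufficiently large absolute $B$ we obtain a tower with
$$G_A=\alpha_A+\beta_Ak_{a_A}\otimes k_{a_A},\qquad\sum_j n_jt_j\lesssim_B\|K\|_2+W.\tag4$$
Lemma 6(a) gives $\|K\|_1\lesssim\|K\|_2+W$. ∎

## 4. Loewner kernels of nearly finite rank

This section contains the main step. For a Loewner kernel, subtracting one kernel $\beta k_s\otimes k_s$ on each annulus improves the factor $\sqrt d$ in (1) to $1/\sqrt d$, at a polynomial cost. Put
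$$e(D)=\inf\{\|K-\beta k_s\otimes k_s\|_D:\ \beta\in\mathbb C,\ s\in(\mathbb C\cup\{\infty\})\setminus D\}.$$

**Proposition 7.** *There is an absolute integer $b$ such that for all sufficiently large $d$, every measure $\mu$, every Loewner kernel $K\in L^2(\mu\times\mu)$, every packing and every $t>0$,*
$$\#\{D:e(D)>t\}\lesssim d^b\big(1+\sigma_d(K)^2/t^2\big)+d^{-1/2}\|K\|_2/t .$$

*Proof.* Normalize $\|K\|_2=1$, and put $\eta=\sigma_d(K)$ and $\varepsilon=d^{-2}$. The count never exceeds $t^{-2}$, so we may assume $\eta\le d^{-b/2}$, where $b\ge4$.

Below, "polynomially many" means $O(d^C)$ with $C$ absolute and independent of $b$. We shall discard polynomially many members of the packing, restricting $\mu$ to the union of the others. Members that miss $X$ have $e(D)=0$ and are ignored.

*Step 1: approximation by Cauchy kernels.* Let $L=\sum_{i\le d}s_iu_i\otimes v_i$ be a best rank $d$ approximation of $K$, in Schmidt form. Put $\nu=\sum|v_i|^2\mu$, a measure of mass at most $d$. Lemma 3, applied to the annuli with $\nu(A)>\varepsilon^2$, gives a cover of polynomial size with $\nu(4A)\le\varepsilon^2$.

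Discard the members of the packing that contain an uncovered point of $X$ or the centre of an annulus of the cover. Apply Lemma 1(c), with $\delta=\varepsilon$, to the maps $(z-c)/R$ and $(z-c)/r$ (when $r>0$) of all annuli of the cover. This produces $n$ groups, with $n$ polynomial. We denote their unions by $P,Q,\dots$.

For each $P$ fix a member $A(P)$ of the cover that meets $P$. Call $P\times Q$ *near* if $Q\subset4A(P)$, and *far* otherwise. Since
$$|L(x,y)|^2\le\sum_i s_i^2|u_i(x)|^2\cdot\sum_i|v_i(y)|^2,$$
the norm of $L$ on the union of the near rectangles is at most $\varepsilon$. The norm of $K$ there is at most $2\varepsilon$.

If $P\times Q$ is far, one of our affine maps sends a point of $P$ and a point of $Q$ to chordal distance $\gtrsim1$, with one of the two images in the unit disc. Both sets have images of chordal diameter at most $\varepsilon$. Hence
$$\min(\operatorname{diam}P,\operatorname{diam}Q)\lesssim\varepsilon\operatorname{dist}(P,Q).$$
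Freezing the variable in the smaller set gives
$$\frac1{x-y}=\pm(1+O(\varepsilon))\,k_s(x)k_{s'}(y)\quad\text{on }P\times Q,$$
where either $s\in Q$ and $s'=\infty$, or $s=\infty$ and $s'\in P$.

Let $K_1=\pm(f(x)-f(y))k_s(x)k_{s'}(y)$ on far rectangles and $K_1=0$ on near ones. Then $\|K-K_1\|_2\lesssim\varepsilon$. On a far rectangle,
$$K_1=u\otimes v'+v\otimes u',\tag5$$
where $v$ and $v'$ are $k_s$ and $k_{s'}$ normalized in $L^2(P)$ and $L^2(Q)$. We may arrange that $u'\perp v'$. The two terms are then orthogonal, so $\|u\|,\|u'\|\lesssim1$.

*Step 2: compression.* Let $V_P$ consist of the normalized constant on $P$ and the normalized functions $k_s$ on $P$ that occur in (5). Then $|V_P|\le2n+1$. Within each $P$, apply Lemma 1(c) with $\delta=\varepsilon n^{-3/2}$ to the nonconstant ratios of elements of $V_P$, which are Möbius maps. This gives polynomially many subgroups, with unions $H$.

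For $H\subset P$, choose $v_H\in V_P$ of largest modulus at one fixed point of $H$. For every $v\in V_P$ there is then a constant $c$ with $|v-cv_H|\lesssim\delta|v_H|$ on $H$. Let $\Pi$ be the orthogonal projection onto the span of the functions $v_H1_H$. Then
$$\|(1-\Pi)(v1_P)\|^2\lesssim\delta^2\sum_{H\subset P}\int_H|v_H|^2d\mu\le\delta^2|V_P| .$$
Let $T$ be obtained from $K$ by applying $1-\Pi$ in each variable. Summing (5) in squares over at most $n^2$ rectangles gives
$$\|T\|_2\lesssim\varepsilon+\delta n^{3/2}\lesssim\varepsilon.$$

Compression does not increase $\sigma_d$. Thus $T=L'+E'$ with $\|E'\|_2\le\eta$ and $\|L'\|_1\lesssim\sqrt d\,\varepsilon$. Put $\kappa_H=\|K\|_H$ and $\theta_H=\|T\|_H$. For $b$ large we have $(\#\{H\})^{1/2}\eta\le\varepsilon$, and therefore
$$\sum_H\kappa_H\lesssim\sqrt d,\qquad\sum_H\theta_H\lesssim\sqrt d\,\varepsilon.\tag6$$

*Step 3: a three-point identity.* Fix $H$ and drop the subscript. Let $k$ be $v_H$ normalized in $L^2(H)$. It is a multiple of some $k_s$ with $s\notin\overline H$. Put $\mathbb P=|k|^2\mu|_H$, a probability measure, and let $\tilde K=K/(k\otimes k)$ and $\tilde T=T/(k\otimes k)$. Since $K$ is symmetric,
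$$\tilde K(x,y)=U(x)+U(y)+\tilde T(x,y),\qquad\|U\|_{L^2(\mathbb P)}\le\kappa,\quad\|\tilde T\|_{L^2(\mathbb P\times\mathbb P)}=\theta.$$
Here $U(x)=\int\tilde K(x,y)\,d\mathbb P(y)-\frac12\iint\tilde K\,d\mathbb P\,d\mathbb P$. For $D\subset H$ and any constant $c_D$, the approximant $2c_Dk\otimes k$ gives
$$e(D)\le\|T\|_D+2\,\mathbb P(D)^{1/2}\|U-c_D\|_{L^2(D,\mathbb P)}.\tag7$$

Let $w=k_s$ if $s$ is finite, and $w(x)=x$ otherwise. Then $(w(x)-w(y))\tilde K(x,y)$ is a constant multiple of $f(x)-f(y)$. For $p\ne q$ put $h(x)=(w(x)-w(p))/(w(q)-w(p))$. It follows that
$$\tilde K(p,q)=h(x)\tilde K(x,p)+(1-h(x))\tilde K(x,q),$$
and hence
$$U(x)=\mathrm{const}+h(x)\big(U(q)-U(p)\big)-h(x)\tilde T(x,p)-(1-h(x))\tilde T(x,q).\tag8$$

By Chebyshev's inequality, choose $p$ with $|U(p)|\le2\kappa$ and $\|\tilde T(\cdot,p)\|\le2\theta$. Choose $\rho\ge0$ with
$$\mathbb P(|w-w(p)|>\rho)\le\varepsilon\le\mathbb P(|w-w(p)|\ge\rho).$$
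For annuli contained in $\{|w-w(p)|>\rho\}$, take $c_D=0$. By Cauchy–Schwarz, their last terms in (7) add up to at most $2\sqrt\varepsilon\,\kappa$. If $\rho=0$, at most one other annulus remains, and we discard it.

If $\rho>0$, Chebyshev's inequality gives a point $q$ with
$$|w(q)-w(p)|\ge\rho,\qquad|U(q)|\le2\kappa/\sqrt\varepsilon,\qquad\|\tilde T(\cdot,q)\|\le2\theta/\sqrt\varepsilon.$$
The function $h$ is a Möbius map. Discard the $O(\varepsilon^{-2})$ annuli with $d_h(D)>\varepsilon$. Each annulus not yet treated contains a point with $|h|\le1$. On it, therefore, $|h|\le2$ and $h$ oscillates by $O(\varepsilon)$. By (8) we can choose $c_D$ so that
$$|U-c_D|\lesssim\sqrt\varepsilon\,\kappa+|\tilde T(\cdot,p)|+|\tilde T(\cdot,q)|\quad\text{on }D.$$

By Cauchy–Schwarz, the last terms in (7) for all retained $D\subset H$ add up to $O(\sqrt\varepsilon\,\kappa+\theta/\sqrt\varepsilon)$. Summing over $H$ and using (6) gives $O(\sqrt{d\varepsilon})=O(d^{-1/2})$. Also $\sum\|L'\|_D\lesssim\sqrt d\,\varepsilon$.

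So, outside polynomially many annuli, $e(D)\le e'(D)+\|E'\|_D$ with $\sum e'(D)\lesssim d^{-1/2}$ and $\sum\|E'\|_D^2\le\eta^2$. The proposition follows for $b$ large enough. ∎

## 5. A tower for a trace class kernel

**Proposition 8.** *If $\|K\|_1<\infty$, there is a tower with an absolute base $B$ such that*
$$G_A-G_{\hat A}=\beta_Ak_{s_A}\otimes k_{s_A}\quad(s_A\notin4A),\qquad\sum_jn_jt_j\lesssim\|K\|_1.$$

*Proof.* Let $m$ be a large integer and $d=m^4$. Until $m$ is fixed, implicit constants are independent of $m$ and $B$.

Suppose levels $0,\dots,j$ are built. For $A\in\mathcal T_j$ put $K_A=(K-G_A)1_{2A\times2A}$. Divide $\mathcal T_j$ into $O(1)$ classes, in each of which the annuli $4A$ are disjoint. For one class, use (3) with $Y=X\cap\bigcup2A$ and $A(x)=A$ on $2A$. On $Y\times Y$ it reads $K=\bigoplus K_A+F$. By Lemma 6(b),
$$\sigma_{33mn_j}\Big(\bigoplus K_A\Big)\le E_j:=\sigma_{n_j}(K)+\sum_{i<j}2^{-m(j-i)}n_i^{1/2}t_i .$$
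A block diagonal operator has a block diagonal best approximation of any given rank. Combining the classes, we get integers $d_A\ge0$ with
$$\sum_{A\in\mathcal T_j}d_A\lesssim mn_j,\qquad\sum_{A\in\mathcal T_j}\sigma_{d_A}(K_A)^2\lesssim E_j^2.$$

On $D\subset2A$, admit the kernels $G_A+\beta k_s\otimes k_s$ with $s\notin D$. We count the members of a packing that meet $X$ and are not good at level $t$.

If $d_A\le d$, apply Proposition 7 to $K_A$ and $\mu|_{2A}$. If $d_A>d$, apply (1) with rank $d_A$, and note that
$$\sum_{d_A>d}\sqrt{d_A}\le d^{-1/2}\sum d_A\lesssim n_j/m.$$
Together with (L), this bounds the count by a constant times
$$d^b\big(n_j+E_j^2/t^2\big)+\frac{n_jt_j}{mt}.$$
This is $O(d^bn_j)$ for
$$t=t_{j+1}:=\frac{t_j}{md^b}+n_j^{-1/2}E_j.$$
Lemma 5 therefore supplies level $j+1$, provided $B=C_1d^b$ with a suitable absolute integer $C_1$.

The numbers $a_j=n_jt_j$ satisfy
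$$a_{j+1}=\frac{C_1}{m}a_j+B\,n_j^{1/2}\sigma_{n_j}(K)+B\sum_{i<j}\big(2^{-m}B^{1/2}\big)^{j-i}a_i .$$
Since $B$ is polynomial in $m$, we can fix $m$ so that
$$C_1/m+B\sum_{h\ge1}(2^{-m}B^{1/2})^h\le\tfrac12.$$
Summing the recursion up to a finite level and absorbing gives
$$\sum_j a_j\lesssim\|K\|_2+\sum_j n_j^{1/2}\sigma_{n_j}(K).$$
If $s_1\ge s_2\ge\dots$ are the singular values of $K$, then $\sigma_{n_j}(K)\le\sum_{i\ge j}n_{i+1}^{1/2}s_{n_i}$. So the last sum is $\lesssim\sum_i n_is_{n_i}\lesssim\|K\|_1$. ∎

## 6. Merging poles: the lower bound

Take the tower of Proposition 8. At level $j$, the kernel $G_A$ may have $j$ poles. We must replace them by a single pole and a constant.

For $A\ne A_0$ define the measure $p_A=|\beta_A||k_{s_A}|^21_{4A}\,\mu$. Its mass is $\|G_A-G_{\hat A}\|_{4A}$. Let $m_i$ be the total mass of these measures at level $i$, with $m_0=0$. Then $m_i\le n_i(t_i+t_{i-1})$, so $\sum m_i\lesssim\|K\|_1$.

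We use one elementary estimate. Let $D\subset4A$, and suppose that $k_{s_A}/k_a$ oscillates on $D$ by at most $\gamma\inf_D|k_{s_A}/k_a|$, where $\gamma\lesssim1$. Freezing this ratio at one point gives
$$\inf_\beta\|\beta_Ak_{s_A}\otimes k_{s_A}-\beta k_a\otimes k_a\|_D\lesssim\gamma\,p_A(D).\tag9$$

Let $S_j$ consist of $0$ and all finite poles $s_A$ of levels at most $j$, so that $|S_j|\le2n_j$. Fix $j$ and a packing whose members meet $X$. Apply (L) to $\mathcal T_j$ and to the cover given by Lemma 2 for $Z=S_j$. After discarding $O(n_j)$ members, each remaining $D$ has two properties.

- It lies in $2A_j$ for some $A_j\in\mathcal T_j$, whose ancestors we call $A_0,\dots,A_{j-1}$.
- It misses $S_j$ and satisfies (2) for a set $\Gamma$ that is empty or a cluster of $S_j$.

On $D$, the kernel $K$ is within $t_j$ of $\sum_{i=1}^j\beta_{A_i}k_{s_{A_i}}\otimes k_{s_{A_i}}$. Terms with pole $\infty$ are already constant.

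*Poles in $\Gamma$.* Choose $a\in\Gamma$ that enters the sets $S_i$ as early as possible. If $s=s_{A_i}\in\Gamma$, then both $s$ and $a$ belong to $\Gamma'=\Gamma\cap S_i$, which is a cluster of $S_i$. If $s\ne a$, put $\varphi_{\Gamma'}(z)=(z-z_{\Gamma'})/\operatorname{diam}\Gamma'$, where $z_{\Gamma'}\in\Gamma'$ is fixed in advance. By (2), the ratio
$$k_s/k_a=1+\frac{s-a}{x-s}$$
is within $1/3$ of $1$ on $D$, and its oscillation there is $O(d_{\varphi_{\Gamma'}}(D))$.

Discard $D$ if $d_{\varphi_{\Gamma'}}(D)>(n_i/n_j)^{1/4}$ for some $i\le j$ and some nonsingleton cluster $\Gamma'$ of $S_i$. By Lemma 1(a), this removes
$$\lesssim\sum_{i\le j}n_i(n_j/n_i)^{1/2}\lesssim n_j$$
members. On the others, move all poles in $\Gamma$ to $a$. By (9), the errors summed over the packing are at most a constant times
$$m_j^*:=\sum_{i\le j}(n_i/n_j)^{1/4}m_i .$$
So, outside $n_j$ further members, the error on $D$ is $O(m_j^*/n_j)$.

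*Finite poles outside $\Gamma$.* Move these to $\infty$. By (2), estimate (9) applies with $\gamma\lesssim\operatorname{diam}D/\operatorname{dist}(s,D)\le1$. For $l\in\mathbb Z$ put
$$\nu_l=\sum_{A:\ s_A\ne\infty}1_{\{2^l\le|x-s_A|<2^{l+1}\}}\,p_A ,$$
summing over the whole tower. The error on $D$ is at most a constant times
$$r(D):=\sum_{l:\ 2^{l+1}>\operatorname{diam}D}2^{-l}\operatorname{diam}(D)\,\nu_l(D).$$

If $r(D)>t$, summing a geometric series shows that $(2^{-l}\operatorname{diam}D)^{1/2}\nu_l(D)\gtrsim t$ for one of these $l$. Assign $D$ to a dyadic square $Q$ of side $2^l$ that meets it. Then $D$ lies in the concentric square $5Q$.

Suppose $q\ge1$ annuli are assigned to $Q$. They satisfy $\sum\nu_l(D)\le\nu_l(5Q)$ and, by comparing areas, $\sum(2^{-l}\operatorname{diam}D)^2\lesssim1$. For one of them, both summands are at most three times their averages. Hence $t\lesssim q^{-5/4}\nu_l(5Q)$. Consequently
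$$\#\{D:r(D)>t\}\le q(t):=\sum_l\sum_Q\big\lfloor(C\nu_l(5Q)/t)^{4/5}\big\rfloor.$$
The function $q$ depends neither on $j$ nor on the packing. Since $\int_0^\infty\lfloor(c/t)^{4/5}\rfloor\,dt\le5c$, we have
$$\int_0^\infty q(t)\,dt\lesssim\sum_i m_i\lesssim\|K\|_1 .$$

*Conclusion.* Put $\tau_j=t_j+m_j^*/n_j$, so that $\sum n_j\tau_j\lesssim\|K\|_1$. We have shown that $\omega(D)\lesssim\tau_j+r(D)$ for all but $O(n_j)$ members of any packing. So, for an absolute $C\ge1$,
$$N(Ct)\lesssim n_j+q(t)\qquad\text{whenever }t\ge\tau_j.$$
For $t\ge\tau_0=\|K\|_2$ we have $N(Ct)=0$. For smaller $t$, use the first $j$ with $\tau_j\le t$. This gives
$$N(Ct)\lesssim q(t)+\sum_{j\ge1}n_j1_{\{t<\tau_{j-1}\}}.$$
Integrating in $t$ yields $W\lesssim\|K\|_1$. Since $\|K\|_2\le\|K\|_1$, Theorem B is proved. ∎

## 7. Consequences

### Proof of Theorem A

The seminorm $\|f\|_{\mathrm{CL}(E)}$ is comparable, with absolute constants, to the supremum of the Schur multiplier norms of the finite submatrices of $\mathfrak Df$ [AP3, §3.3].

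By duality, the multiplier norm of a finite matrix $M$ is the supremum of the trace norms of $(u_xM_{xy}v_y)$ over unit vectors $u,v$. Take $u=v$ in one direction and $\mu=(|u|^2+|v|^2)/2$ in the other. This gives
$$\|f\|_{\mathrm{CL}(E)}\asymp\sup_\mu\|\mathfrak Df\|_{S_1(L^2(\mu))},\tag{10}$$
with $\mu$ as in Theorem A. Now apply Theorem B and the inequalities $\|\mathfrak Df\|_2\le\|f\|_{\rm Lip}\le\|f\|_{\rm CL}$. ∎

### Proof of Theorem C

Assume $0<\|K\|_1<\infty$ and take the tower (4). By Theorem B, $\sum n_jt_j\lesssim\|K\|_1$. We first replace its kernels by bounded ones.

*Claim. Let $G=\alpha+\beta k_a\otimes k_a$. For all but $O(1)$ members $D$ of any packing, either $|G|\le24$ on $D\times D$, or $\|K\|_D\le12\|K-G\|_D$.*

For $\beta=0$ this follows from $|K|\le1$. Otherwise choose $u_0$ with $u_0^2=-\alpha$, and put $\lambda=\max(1,|u_0|)$ and $p_\pm=\lambda(\sqrt\beta\,k_a\pm u_0)$. Then
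$$G=\frac{p_+\otimes p_-+p_-\otimes p_+}{2\lambda^2},\qquad|p_+-p_-|=2\lambda|u_0|.$$
By Lemma 1(a), after $O(1)$ exceptions, each of $|p_\pm|$ is either at most $4$ throughout $D$ or at least $3$ throughout $D$. If one of them is at most $4$, then $|G|\le24$.

Otherwise $|p_+p_-|\ge3\lambda^2$ on $D$. Divide $D$ into $144$ parts, according to the sectors of opening $\pi/6$ that contain $p_+$ and $p_-$. For $x,y$ in the same part, the two terms of $G(x,y)$ differ in argument by at most $\pi/3$. By the arithmetic-geometric mean inequality, $|G(x,y)|\ge3\cos(\pi/6)>2$. Thus $\|K-G\|_D\ge\mu(D)/12\ge\|K\|_D/12$, which proves the claim.

By the claim and (L), all but $O(n_j)$ members of any packing admit an approximant $\alpha+\beta k_a\otimes k_a$ that is bounded by $24$ and has error at most $12t_j$. The constant in $O(n_j)$ does not depend on $B$. So if $B$ was chosen large enough, Lemma 5 builds a second tower with the same base, errors $t'_{j+1}=12t_j$, and kernels $G_A$ of rank at most two and bounded by $24$.

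For this tower, apply the telescoping identity (3) to $\Phi(K)$ and $\Phi(G_A)$. Write
$$\Phi(u)-\Phi(v)=(u-v)\Psi_1(u,v)+\overline{(u-v)}\,\Psi_2(u,v)$$
with smooth $\Psi_1,\Psi_2$. The proof of Lemma 6(a) then gives $\|\Phi(K)\|_1\lesssim_\Phi\sum n_jt_j'$, provided the factors $\Psi_i(G_A,G_{\hat A})$ and $\Psi_i(K,G_{\hat A})$ are uniformly bounded Schur multipliers on the rectangles where they occur.

To verify this, note that a bounded kernel of rank at most two is a sum of two products of bounded functions, with uniform bounds. (Use an Auerbach basis of its column space.) On a separated rectangle, Lemma 4 with $l=1$ gives $K=J/(1-\zeta)$, where $J$ is bounded of rank at most two, and $\zeta$ has rank at most one with $|\zeta|\le1/2$.

So each factor is a fixed smooth function of boundedly many bounded functions of $x$ and of $y$. Cut this smooth function off and expand it in an absolutely convergent Fourier series. Each exponential is a product of unimodular functions of $x$ and of $y$, so the multiplier norm is $O_\Phi(1)$. This proves the first assertion.

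For the second, choose $\Phi$ with $\Phi(0)=0$ and $\Phi(z)=1/z$ for $|z|\ge c$. Then $\mathfrak D(f^{-1})(f(x),f(y))=\Phi(\mathfrak Df(x,y))$, and (10) finishes the proof. ∎

### Truncated Toeplitz operators

Trace class criteria for truncated Toeplitz operators were known for special symbols or special inner functions; see [R], [Be] and [LR].

**Corollary 9.** *Let $\theta$ be any nonconstant inner function, and identify $H^2\ominus\theta H^2$ with $L^2(\mu)$ for a Clark measure $\mu$ of $\theta$. A truncated Toeplitz operator $T$ is trace class if and only if it has a kernel $T(x,y)\in L^2(\mu\times\mu)$ and $W(K,\mu)<\infty$ for $K(x,y)=\bar y\,T(x,y)$.*

*Proof.* By Theorem B, it suffices to show that $K$ is a Loewner kernel when $T$ is Hilbert–Schmidt.

Let $S$ be the compressed shift and $e$ the reproducing kernel at $0$. Sarason [S, Theorem 4.1] proved that $T-STS^*=\langle\cdot,e\rangle u+\langle\cdot,v\rangle e$ for some $u,v$. The Clark unitary $U$ differs from $S$ by an operator with range $\mathbb Ce$, so $T-UTU^*$ has the same form. In $L^2(\mu)$, the operator $U$ is multiplication by $z$ and $e$ is constant. Hence $(y-x)K(x,y)=g(x)+h(y)$ almost everywhere, for some $g,h$.

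If $g+h$ were nonzero on a set of positive measure, we would have $|g(x)+h(y)|\ge c>0$ on some $Y\times Y$ with $\mu(Y)>0$. Dividing the circle into $n$ equal arcs would give $\|K\|_2^2\gtrsim c^2n\,\mu(Y)^2$ for every $n$, which is impossible. So $h=-g$. ∎

## 8. Proof of Theorem D

Recall that $\psi$ is continuous, nondecreasing and subadditive, with $\psi(0)=0$. Let $\Lambda$ be a large absolute integer and put $c_k=\psi(\Lambda^k)-\psi(\Lambda^{k-1})$. For digits $\epsilon_k\in\{0,1\}$, $k\in\mathbb Z$, that vanish for large $k$, define
$$f\Big(\sum_k\epsilon_k\Lambda^k\Big)=\sum_k(-1)^k\epsilon_kc_k.$$
If the highest digit at which $x$ and $y$ differ is $k$, then $|x-y|\ge\Lambda^k/2$ and $|f(x)-f(y)|\le\psi(\Lambda^k)\le2\psi(|x-y|)$. Extend $f$ to $\mathbb R$ with the same bound by McShane's formula. The required function is $f/2$.

Comparing the point with all even digits up to $k$ equal to one and the point with all odd digits up to $k$ equal to one gives
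$$\Omega_f(\Lambda^k)\ge\psi(\Lambda^k).\tag{11}$$

*A lower bound for the trace norm.* Fix $p<q$. Let $\mu$ be the uniform probability measure on the set $X$ of points whose nonzero digits lie in $(p,q]$. Put $K=\mathfrak Df$, $b_k=(-1)^kc_k\Lambda^{-k}$ and $\Sigma=\sum_{p<k\le q}|b_k|$.

Let $B_k$ be the mean of $K$ over the pairs whose highest differing digit is $k$. Then
$$|B_k-b_k|\lesssim\Lambda^{-1}|b_k|+\sum_{p<l<k}\Lambda^{l-k}|b_l|,$$
so $\sum|B_k-b_k|\lesssim\Sigma/\Lambda$. Put $B_p=0$. Since the $b_k$ alternate in sign, for $\Lambda$ large we get
$$\sum_{p<k\le q}|B_k-B_{k-1}|\ge\Sigma/2.$$

Let $I\subset X$ be obtained by fixing the digits above $k$. The mean $M_k$ of $K$ on $I\times I$ does not depend on $I$. We have $M_p=0$ and $B_k=2M_k-M_{k-1}$. The normalized Haar function of $I$ satisfies $\langle Kh_I,h_I\rangle=\mu(I)(M_{k-1}-M_k)$. The Haar functions are orthonormal, so
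$$\|K\|_1\ge\sum_k|M_k-M_{k-1}|\ge\Sigma/6.$$

*Passage to operators.* By trace duality there is a matrix $T$ on $\ell^2(X)$ with $\|T\|\le1$ and $\sum K_{xy}T_{xy}=|X|\,\|K\|_1$. Testing on the constant vector shows that the entrywise product $(K_{xy}T_{xy})$ has norm at least $\Sigma/6$.

Put $\delta=\Lambda^{p+1}$, so that $X\subset\delta\mathbb Z$. Let $H=\operatorname{diag}(x)$, and let $Y_{xy}=\delta T_{xy}/(x-y)$ with zero diagonal. The matrix $1/(m-n)$ with zero diagonal is a Schur multiplier of norm $\pi/2$ on $\mathbb Z$ [AP2, §2]. Hence
$$\|Y\|\le\pi/2,\qquad\|[H,Y]\|\le2\delta,\qquad\|[f(H),Y]\|\ge\delta\Sigma/6 .$$
Replace $Y$ by its real or imaginary part, losing at most a factor $2$ in the last bound.

The unitary $U=Y/\pi+i(1-Y^2/\pi^2)^{1/2}$ satisfies $\|[H,U]\|\lesssim\delta$, by its power series. Since $Y=\frac\pi2(U+U^*)$ and $\Omega_f$ is subadditive,
$$\delta\Sigma\lesssim\|[f(H),U]\|=\|f(U^*HU)-f(H)\|\lesssim\Omega_f(\delta).$$
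Let $q\to\infty$, add (11), and use $\psi(\Lambda^k)=\psi(\Lambda^p)+\sum_{p<l\le k}c_l$. This gives
$$\Omega_f(\delta)\gtrsim\delta\sum_{k>p}\psi(\Lambda^k)\Lambda^{-k}\gtrsim\delta\int_\delta^\infty\frac{\psi(t)}{t^2}\,dt .$$
Monotonicity and subadditivity extend the bound from powers of $\Lambda$ to all $\delta>0$. The last assertion of Theorem D is the case $\psi(t)=\min(t,1)$. ∎
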